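\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\df}{\operatorname{def}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}

\begin{document}

\begin{center}
{\LARGE\bf A C$^*$-simple group with a McDuff factor\vspace{0.5ex}\\ whose reduced C$^*$-algebra is not $\cZ$-stable}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct a finitely presented group $G$ such that $\Cr(G)$ is simple, exact, monotracial and has strict comparison, and such that the II$_1$ factor $\rL G$ is McDuff, although $\Cr(G)$ does not absorb the Jiang--Su algebra. So the theorem of Matui and Sato does not extend to group C$^*$-algebras. The obstruction is a character on the central sequence algebra. We also prove that such characters are the only obstruction to $\cZ$-stability, and use this to determine the $\cZ$-stable members of a family of C$^*$-simple groups.
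\end{abstract}

\section{Introduction}

McDuff proved in \cite{McD} that a separable II$_1$ factor absorbs the hyperfinite factor tensorially if and only if it has two central sequences that do not asymptotically commute. Such factors are called \emph{McDuff}. Among C$^*$-algebras, the role of the hyperfinite factor is played by the Jiang--Su algebra $\cZ$ of \cite{JS}, and $A$ is called \emph{$\cZ$-stable} if $A \cong A \ot \cZ$.

This is again a property of central sequences, now for the operator norm. Fix a free ultrafilter $\omega$ on $\N$. For a unital separable C$^*$-algebra $A$, let $A_\omega$ be the norm ultrapower and put $F(A) = A_\omega \cap A'$. Then $A$ is $\cZ$-stable if and only if $\cZ$ embeds unitally into $F(A)$, see \cite[Theorem 2.2]{TW}. Since $\cZ$ has no characters, a character on $F(A)$ rules out $\cZ$-stability.

Let $A$ be simple, exact and infinite dimensional, with a unique trace $\tau$. If $A$ is $\cZ$-stable, then $\pi_\tau(A)''$ is McDuff and $A$ has strict comparison \cite{Ror}. Matui and Sato \cite{MS} proved the converse for nuclear $A$, and their theorem was recently extended to arbitrary trace spaces in \cite{OAI}. Niu and Wang \cite{NW} showed that nuclearity cannot simply be dropped. Their example is tracially AF, so it is not the reduced C$^*$-algebra of a non-amenable group. Meanwhile, strict comparison has been established for large classes of C$^*$-simple groups \cite{AGKP,Oz,Rob}. For every non-trivial C$^*$-simple group $G$, we have
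\begin{align*}
\Cr(G) \text{ is $\cZ$-stable} \;&\Longrightarrow\; \rL G \text{ is McDuff} \\
&\Longrightarrow\; \rL G \text{ has property Gamma} \;\Longrightarrow\; G \text{ is inner amenable.}
\end{align*}
The last implication is due to Effros \cite{Ef}. Vaes \cite{Va} proved that its converse fails, and a finitely generated example is given in \cite{FG}. It is classical that property Gamma does not imply the McDuff property \cite{DL}. This leaves the first implication: if $G$ is C$^*$-simple and $\rL G$ is McDuff, must $\Cr(G)$ be $\cZ$-stable, at least when it has strict comparison? To our knowledge, this question was open. We refer to \cite{KP} for a recent discussion of $\cZ$-stability for groups whose factor has property Gamma.

We show that the answer is no. The simplest counterexample is $\F_\infty \rtimes S_\infty$, where finitary permutations act on a free basis, and a variant of it is finitely presented. We then give a family of C$^*$-simple groups $G_H$, indexed by the non-trivial countable groups $H$, such that $\rL G_H$ is McDuff exactly when $H$ is non-abelian, while $\Cr(G_H)$ is $\cZ$-stable exactly when $H$ is non-amenable.

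The method comes from \cite{Va}. There, spectral gap and a tower of amalgamated free products confine all almost central vectors to an amenable subgroup. What survives are the averaging projections of large finite subgroups. They are too small to be noticed by the II$_1$ factor, but after normalization they witness inner amenability. We use such a tower and observe that the confinement is uniform over all vectors, so that it gives an estimate in operator norm. The C$^*$-algebra does notice the small projections, and the corresponding vector states produce a character on $F(\Cr(G))$.

\subsubsection*{Attribution}
The proof of Lemma \ref{lem.gap} is a version of the paradoxical decomposition argument of \cite{MvN}. Characters of $F(A)$, and the existence of two orthogonal full elements, were studied by Kirchberg and R{\o}rdam in \cite{KR15}. Lemma \ref{lem.join} refines a standard way of combining commuting order zero maps, cf.\ \cite{KR14}.

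For the positive half of the result on $G_H$, we prove in Theorem \ref{thm.char} that $A$ is $\cZ$-stable whenever $F(A)$ has no characters. This was asked in \cite{KR15} and, for infinite tensor powers, in \cite{DT}. Its proof does not use the method of \cite{Va}, and the counterexamples do not depend on it. It may have been obtained elsewhere in the recent work on $\cZ$-stability, and we claim no priority for it.

\section{Construction of the groups}

Let $W$ be a countable group acting faithfully on a countably infinite set $I$. Denote by $\F_I$ the free group with basis $(t_i)_{i \in I}$ and put
\begin{equation}\label{eq.G}
G := \F_I \rtimes W \; , \quad\text{where}\quad w t_i w^{-1} = t_{w \cdot i} \; .
\end{equation}
Choose one point in every orbit and let $L_0,L_1,\ldots$ be the stabilizers of these points. Then $G$ is the union of the finite or infinite tower
$$G_0 = W \; , \qquad G_{N+1} = G_N *_{L_N} (L_N \times \Z) \; .$$
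We use three choices of $W$.
\begin{enumerate}
\item[(a)] $I = \N$ and $W = S_\infty$ is the group of finitely supported permutations.
\item[(b)] $I = \{1,2,3\} \times \N$ and $W$ is Houghton's group. It consists of the permutations $w$ of $I$ for which there exist $m_1,m_2,m_3 \in \Z$ such that $w(l,n) = (l,n+m_l)$ for $l=1,2,3$ and all large $n$.
\item[(c)] Given a non-trivial countable group $H$, we let $W = \bigoplus_{n \in \N} H$ act on $I = \N \times H$ by $w \cdot (n,h) = (n,w_n h)$. In this case, we denote the group \eqref{eq.G} by $G_H$.
\end{enumerate}

\begin{theorem}\label{thm.main}
In the cases {\rm (a)} and {\rm (b)}, the C$^*$-algebra $\Cr(G)$ is simple and exact, with a unique trace, stable rank one and strict comparison, and $\rL G$ is a McDuff II$_1$ factor. Nevertheless, $F(\Cr(G))$ has a character, so that $\Cr(G)$ is not $\cZ$-stable. In case {\rm (b)}, the group $G$ is finitely presented.
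\end{theorem}

\begin{theorem}\label{thm.family}
For every non-trivial countable group $H$, the C$^*$-algebra $\Cr(G_H)$ is simple, with a unique trace and strict comparison, and $\rL G_H$ has property Gamma. Moreover,
\begin{enumerate}
\item $\rL G_H$ is McDuff if and only if $H$ is non-abelian;
\item $\Cr(G_H)$ is $\cZ$-stable if and only if $H$ is non-amenable.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm.main}}

In the three lemmas of this section, $G$ is any group of the form \eqref{eq.G}. We write $A = \Cr(G) \subset \rL G$, with canonical unitaries $(u_g)_{g \in G}$ and trace $\tau$. The representation $\pi$ of $G$ on $\ell^2(G)$ is defined by $\pi(g)\delta_k = \delta_{gkg^{-1}}$. It satisfies $\pi(g) x \pi(g)^* = u_g x u_g^*$ for all $x \in \rL G$. For a finite subset $J \subset I$, let $W_J < W$ be its pointwise stabilizer and let $P_J$ be the orthogonal projection of $\ell^2(G)$ onto $\ell^2(W_J)$.

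\begin{lemma}\label{lem.selfless}
The C$^*$-algebra $A$ is simple and has a unique trace, stable rank one and strict comparison. In particular, $\rL G$ is a II$_1$ factor.
\end{lemma}
\begin{proof}
By \cite[Theorem 3.1]{Rob}, all these properties hold if $(A,\tau)$ is selfless. By \cite[Theorem 1]{Oz}, this is the case if $G$ has a topologically free extreme boundary. So it suffices to find an action of $G$ on an infinite compact Hausdorff space $X$ such that
\begin{enumerate}
\item[(i)] for all non-empty open $U,V \subset X$, there is a $g \in G$ with $g \cdot (X \setminus U) \subset V$;
\item[(ii)] no $g \neq e$ fixes a non-empty open set pointwise.
\end{enumerate}
Let $X$ be the set of all finite and infinite reduced words in the letters $t_i^{\pm 1}$. For $v \in \F_I$, let $C(v) \subset X$ be the set of words that start with $v$. Sending a word to its set of finite prefixes identifies $X$ with a closed subset of $\{0,1\}^{\F_I}$. The topology of $X$ is thus generated by the sets $C(v)$ and their complements. The group $\F_I$ acts on $X$ by left multiplication and $W$ acts by permuting the letters. This defines an action of $G$. It is continuous, because the generators permute the sets $C(v)$ and their complements.

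Every non-empty open set contains some $C(v)$. Indeed, consider a basic neighborhood of $z \in X$, defined in terms of $C(v_1),\ldots,C(v_m)$. If $z$ is infinite, take for $v$ a prefix of $z$ that is longer than all $v_l$. If $z$ is finite, take $v = z t_i$, where $t_i^{\pm 1}$ does not occur in $z,v_1,\ldots,v_m$.

To prove (i), take $C(v) \subset U$ and $C(v') \subset V$, and choose $i$ such that $t_i^{\pm 1}$ occurs neither in $v$ nor in $v'$. Then $v' t_i v^{-1}$ maps $X \setminus C(v t_i^{-1})$ onto $C(v' t_i)$, and hence maps $X \setminus U$ into $V$.

To prove (ii), assume that $g$ fixes $C(v)$ pointwise. Extending $v$, we may assume that its last letter has exponent $+1$. Then $g$ fixes the words $v$ and $v t_i$ for all $i \in I$. So $v^{-1} g v$ fixes the empty word, which means that it belongs to $W$, and it fixes every $t_i$. Since $W$ acts faithfully on $I$, we get $g = e$.
\end{proof}

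\begin{lemma}\label{lem.gap}
Let $J \subset I$ be finite with $|J| \geq 2$. For all $\xi \in \ell^2(G)$,
$$\|\xi - P_J \xi\| \leq 2 \sum_{j \in J} \|\pi(t_j)\xi - \xi\| \; .$$
\end{lemma}
\begin{proof}
For $j \in J$, the unitary $\pi(t_j)$ acts as the identity on $\ell^2(W_J)$. So we may assume that $P_J \xi = 0$. For $Y \subset G$, put $m(Y) = \sum_{g \in Y} |\xi(g)|^2$. Then
$$|m(t_j Y t_j^{-1}) - m(Y)| \leq \eps_j := 2 \, \|\xi\| \, \|\pi(t_j)\xi - \xi\| \; .$$
Write the elements of $G$ as $g = vw$ with $v \in \F_I$ and $w \in W$. Let $Y_j^{\pm}$ be the set of those $g$ for which the reduced word $v$ starts with $t_j^{\pm 1}$. We have
$$t_j g t_j^{-1} = \bigl(t_j \, v \, t_{w \cdot j}^{-1}\bigr) \, w \; .$$
This element belongs to $Y_j^+$ if $v \neq e$ and $v$ does not start with $t_j^{-1}$. It also belongs to $Y_j^+$ if $v = e$ and $w \cdot j \neq j$. So conjugation by $t_j$ maps $G \setminus (W_{\{j\}} \cup Y_j^-)$ into $Y_j^+$, and
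$$m(G \setminus W_{\{j\}}) \leq m(Y_j^-) + m(Y_j^+) + \eps_j \; .$$
We sum over $j \in J$. On the left, every element of $G \setminus W$ is counted at least twice and every element of $W \setminus W_J$ at least once. On the right, the sets $Y_j^\pm$ are disjoint subsets of $G \setminus W$. Therefore,
$$2 \, m(G \setminus W) + m(W \setminus W_J) \leq m(G \setminus W) + \sum_{j \in J} \eps_j \; .$$
It follows that $\|\xi\|^2 = m(G \setminus W_J) \leq \sum_{j \in J} \eps_j$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem.character}
If $W$ is amenable, then $F(A)$ has a character.
\end{lemma}
\begin{proof}
Fix $J \subset I$ with $|J| = 2$ and write $P = P_J$. Let $y \in A$ and $\xi \in \ell^2(W_J)$. Since $\pi(t_j)\xi = \xi$ for $j \in J$, we have
$$\pi(t_j) y \xi - y \xi = (u_{t_j} y u_{t_j}^* - y) \xi \; .$$
Applying Lemma \ref{lem.gap} to the vector $y\xi$ and taking the supremum over all unit vectors $\xi \in \ell^2(W_J)$, we find that
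\begin{equation}\label{eq.norm}
\|(1-P) y P\| \leq 2 \sum_{j \in J} \|u_{t_j} y - y u_{t_j}\| \; .
\end{equation}
The formula $E(x) = PxP$ defines a unital completely positive map from $A$ to $\Cr(W_J) \subset B(\ell^2(W_J))$, and
$$E(xy) - E(x)E(y) = Px(1-P)yP \; .$$
Because $W_J$ is amenable, its trivial representation extends to a character $\chi$ on $\Cr(W_J)$. By \eqref{eq.norm}, the state $\varphi = \chi \circ E$ satisfies
$$|\varphi(xy) - \varphi(x)\varphi(y)| \leq 2 \, \|x\| \sum_{j \in J} \|u_{t_j} y - y u_{t_j}\| \quad\text{for all}\;\; x,y \in A \; .$$
So the state $(x_n) \mapsto \lim_{n \to \omega} \varphi(x_n)$ on $A_\omega$ is multiplicative on $F(A)$.
\end{proof}

In case (a), with $J = \{0,1\}$, we have $\varphi(x) = \lim_n \tau(e_n x e_n)/\tau(e_n)$, where $e_n$ is the averaging projection of the symmetric group of $\{2,\ldots,n\}$. So $\varphi$ is indeed a limit of vector states of the kind used in \cite{Va}.

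\begin{proof}[Proof of Theorem \ref{thm.main}]
The group $S_\infty$ is locally finite, and Houghton's group has a locally finite normal subgroup with quotient $\Z^2$. So in both cases, $W$ is amenable. Then $G$ is an extension of exact groups, and hence exact by \cite{KW}. By Lemma \ref{lem.character}, $F(A)$ has a character, so that $A$ is not $\cZ$-stable. The other properties of $A$ are given by Lemma \ref{lem.selfless}.

In case (b), $W$ is finitely presented by \cite{Br} and acts transitively on $I$. Renumbering the first ray shows that the stabilizer $L$ of $(1,0)$ is isomorphic to $W$, and hence finitely generated. So $G = W *_L (L \times \Z)$ is finitely presented.

It remains to find two central sequences in $\rL G$ that do not asymptotically commute. In case (a), the transpositions $(n,n+1)$ and $(n+1,n+2)$ do not commute with each other, while both commute with any given $g \in G$ for $n$ large.

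In case (b), choose $s \in W$ such that $s(1,n) = (1,n+1)$ for all $n$. Fix an integer $r \geq 2$. The group $\Z/r\Z \times S_3$ acts faithfully on $r+3$ points. So we can realize it as a subgroup $Q_0 < W$ supported on
$$\{(1,r + l(r+1)) \mid 0 \leq l \leq r+2\} \; .$$
The groups $Q_k = s^k Q_0 s^{-k}$, $0 \leq k \leq r$, have disjoint supports and thus generate their direct product. Let $p_k$ be the averaging projection of the subgroup $\Z/r\Z$ of $Q_k$, and put
$$q_k = (1-p_0) \cdots (1-p_{k-1}) \, p_k \; .$$
The projections $q_k$ are mutually orthogonal, commute with $Q_0,\ldots,Q_r$, and have trace $r^{-1}(1-r^{-1})^k$. Take non-commuting elements $a_0,b_0$ in the subgroup $S_3$ of $Q_0$. Put $a_k = s^k a_0 s^{-k}$ and $b_k = s^k b_0 s^{-k}$, and define the contractions
$$x_r = \sum_{k=0}^{r-1} q_k u_{a_k} \quad\text{and}\quad y_r = \sum_{k=0}^{r-1} q_k u_{b_k} \; .$$
Then
$$\|x_r y_r - y_r x_r\|_2^2 = 2 \sum_{k=0}^{r-1} \tau(q_k) = 2\bigl(1 - (1-r^{-1})^r\bigr) \geq 1 \; .$$
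Since $(1-p_0) \, u_s x_r u_s^* = \sum_{k=1}^r q_k u_{a_k}$, we have
$$u_s x_r u_s^* - x_r = p_0 \, u_s x_r u_s^* + q_r u_{a_r} - q_0 u_{a_0} \; .$$
So $\|u_s x_r u_s^* - x_r\|_2 \leq 3 r^{-1/2}$, and the same holds for $y_r$.

The group $G$ is generated by $s$, the elements $t_i$, and the elements of $W$ that move only finitely many points of the first ray. Each generator of the last two kinds commutes with $x_r$ and $y_r$ for $r$ large. So $(x_r)$ and $(y_r)$ are central sequences, and $\rL G$ is McDuff.
\end{proof}

\section{Proof of Theorem \ref{thm.family}}

In this section, $\ot$ denotes the maximal tensor product of C$^*$-algebras and $D^{(n)}$ is the $n$-fold tensor power of $D$. An element of a unital C$^*$-algebra is \emph{full} if it lies in no proper closed ideal. Equivalently, $1$ lies in the algebraic ideal that it generates. So the full elements form an open set, and tensor products of full elements are full. We denote by $\cZ_{2,3}$ the dimension drop algebra of continuous functions $f : [0,1] \to M_2 \ot M_3$ with $f(0) \in M_2 \ot 1$ and $f(1) \in 1 \ot M_3$.

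\begin{theorem}\label{thm.char}
Let $D$ be a unital C$^*$-algebra without characters. For some $n$, there is a unital $*$-homomorphism $\cZ_{2,3} \to D^{(n)}$. Consequently, a unital separable C$^*$-algebra $A$ is $\cZ$-stable if and only if $F(A)$ has no characters.
\end{theorem}

We write $\precsim$ for Cuntz subequivalence and $[a]$ for the Cuntz class of a positive element $a$. An inequality $k[a] \leq l[b]$ implies that $k[a \ot c] \leq l[b \ot c]$ for every positive $c$. For a contraction $z$ with $z^2 = 0$, the elements $|z|$ and $|z^*|$ are orthogonal and equivalent, and we define the \emph{defect} of $z$ as the positive contraction
$$\df(z) := 1 - |z| - |z^*| \; .$$
We use the following known facts.
\begin{enumerate}
\item[(F1)] The algebra $\cC = \{f \in C([0,1],M_2) \mid f(0) \in \C 1\}$, with generator $t \mapsto t e_{12}$, is the universal unital C$^*$-algebra generated by a contraction with square zero \cite{Lo}.
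\item[(F2)] If a unital C$^*$-algebra $B$ contains a contraction $x$ with $x^2 = 0$ and $\df(x) \precsim (|x^*| - \frac{1}{2})_+$, then there is a unital $*$-homomorphism $\cZ_{2,3} \to B$. This is the implication (ii)$\Rightarrow$(iv) of \cite[Proposition 5.1]{RW}.
\item[(F3)] If $A$ and $D$ are unital and separable and $D$ maps unitally into $F(A)$, then so does the infinite maximal tensor power of $D$ \cite[Corollary 1.13]{Ki}.
\item[(F4)] The infinite tensor power of $\cZ_{2,3}$ is $\cZ$-stable \cite[Theorem 1.1]{DT}. So by (F3), a unital separable $A$ is $\cZ$-stable once $\cZ_{2,3}$ maps unitally into $F(A)$.
\end{enumerate}

\begin{lemma}\label{lem.gauss}
Let $k \geq 2$ and $0 \leq \rho < 1$. There exist $n \geq 1$ and $c \in (\R^k)^{\ot n}$ with the following property. Let $v = (v_j^0,v_j^1)_{j=1}^n$ be any family of pairs of unit vectors in $\R^k$ with $|\langle v_j^0,v_j^1 \rangle| \leq \rho$. For $\sigma \in \{0,1\}^n$, put $v^\sigma = v_1^{\sigma_1} \ot \cdots \ot v_n^{\sigma_n}$. Then $\sigma \mapsto \langle c,v^\sigma \rangle$ takes both a strictly positive and a strictly negative value.
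\end{lemma}
\begin{proof}
Let $\cV$ be the set of all such families. For $v \in \cV$, define
$$f_v(c) = 2^{-n} \sum_\sigma \max(\langle c,v^\sigma \rangle,0) \; .$$
We have to find $c$ such that $f_v(c) > 0$ and $f_v(-c) > 0$ for all $v \in \cV$. Let $c$ be a standard Gaussian vector in $(\R^k)^{\ot n}$. The expectation of $f_v(c)$ is $\beta := (2\pi)^{-1/2}$.

The sum of the orthogonal projections onto the lines $\R v^\sigma$ is the tensor product of $n$ operators, the $j$'th of which has norm $1 + |\langle v_j^0,v_j^1 \rangle|$. So this sum has norm at most $(1+\rho)^n$. By the Cauchy--Schwarz inequality, $f_v$ is Lipschitz with constant $\kappa^{-n/2}$, where $\kappa := 2/(1+\rho) > 1$. Gaussian concentration (see \cite{Le}) then gives
$$\mathbb{P}\bigl(f_v(c) \leq \beta/2\bigr) \leq \exp(-\beta^2 \kappa^n/8) \; ,$$
and the same estimate holds for $f_v(-c)$.

Put $\eta = \beta/(8 n k^{n/2})$. Equip $\cV$ with the distance $\max_{j,i} \|v_j^i - \tilde v_j^i\|$. By the usual volume estimate, $\cV$ has an $\eta$-dense subset $\cV_0$ with at most $(3/\eta)^{2kn} = \exp(O(n^2))$ elements. Also, $\|c\| \leq 2 k^{n/2}$ with probability at least $3/4$. So for $n$ large, there exists a $c$ with $\|c\| \leq 2k^{n/2}$ and $f_v(\pm c) > \beta/2$ for all $v \in \cV_0$.

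If $v$ and $\tilde v$ are at distance at most $\eta$, then $\|v^\sigma - \tilde v^\sigma\| \leq n\eta$ for all $\sigma$, and hence $|f_v(\pm c) - f_{\tilde v}(\pm c)| \leq \beta/4$. So $f_v(\pm c) > \beta/4$ for all $v \in \cV$.
\end{proof}

\begin{lemma}\label{lem.full}
Let $D$ be a unital C$^*$-algebra without characters. Some tensor power of $D$ contains a full element with square zero.
\end{lemma}
\begin{proof}
Since $D$ has no characters, the commutators generate $D$ as an ideal. So we can write
\begin{equation}\label{eq.comm}
1 = \sum_{l=2}^k x_l \, [a_l,a_l'] \, x_l' \; ,
\end{equation}
where $a_l$ and $a_l'$ are self-adjoint contractions. Put $a_1 = 1$ and $\delta = (\sum_l \|x_l\| \, \|x_l'\|)^{-1}$.

Let $\theta$ be a non-zero unital representation of $D$. By \eqref{eq.comm}, there is an $l$ with $\|\theta([a_l,a_l'])\| \geq \delta$. Then the spectrum of $\theta(a_l)$ has diameter at least $\delta$. So $\theta(D)$ has states $\psi^0,\psi^1$ such that the two vectors
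$$\bigl(\psi^i(\theta(a_l))\bigr)_{l=1}^k \in \{1\} \times [-1,1]^{k-1} \; , \quad i = 0,1 \; ,$$
are at distance at least $\delta$. Such pairs of vectors are linearly independent and form a compact set. Hence there is a $\rho < 1$, independent of $\theta$, such that their normalizations $v^0,v^1$ satisfy $|\langle v^0,v^1 \rangle| \leq \rho$.

Take $n$ and $c = (c_{l_1 \cdots l_n})$ from Lemma \ref{lem.gauss}. Put $B = D^{(n)}$ and define the self-adjoint element
$$h = \sum_{l_1,\ldots,l_n} c_{l_1 \cdots l_n} \, a_{l_1} \ot \cdots \ot a_{l_n} \in B \; .$$
We claim that $h_+$ and $h_-$ are both full. Let $\theta$ be an irreducible representation of $B$, with restrictions $\theta_1,\ldots,\theta_n$ to the $n$ copies of $D$. The von Neumann algebras $\theta_j(D)''$ are commuting factors. So multiplication is injective on the algebraic tensor product of the $\theta_j(D)$, and the resulting C$^*$-norm dominates the minimal one \cite[Section IV.4]{Ta}. It follows that every product of states on the $\theta_j(D)$ extends to a state on $\theta(B)$.

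For each $\theta_j$, choose $\psi_j^0,\psi_j^1$ and $v_j^0,v_j^1$ as above. The value of $\psi_1^{\sigma_1} \ot \cdots \ot \psi_n^{\sigma_n}$ at $\theta(h)$ is a strictly positive multiple of $\langle c,v^\sigma \rangle$. So these values take both signs, and $\theta(h_+) \neq 0 \neq \theta(h_-)$. This proves the claim.

Multiplying an expression of $1$ in the ideal generated by $h_+$ with one in the ideal generated by $h_-$, we find finitely many elements $z_l = h_+ y_l h_-$, $1 \leq l \leq N$, that together generate $B$ as an ideal. Note that $z_l z_{l'} = 0$ for all $l,l'$. Take $m \geq 1$ with $2^m \geq N$. Among the $m$-fold tensor products of $h_+$ and $h_-$, choose $N$ distinct ones $h_1,\ldots,h_N \in B^{(m)}$. They are positive, full and mutually orthogonal. Put
$$z = \sum_{l=1}^N z_l \ot h_l \in B \ot B^{(m)} \; .$$
Then $z^2 = 0$. The ideal generated by $z$ contains $z(1 \ot h_l) = z_l \ot h_l^2$, and hence $z_l \ot 1$, for every $l$. So $z$ is full.
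\end{proof}

\begin{lemma}\label{lem.join}
Let $B,B'$ be unital C$^*$-algebras and let $y \in B$, $z \in B'$ be contractions with square zero. There is a contraction $x \in B \ot B'$ with square zero such that $\df(x) = \df(y) \ot \df(z)$, and such that
$$|x^*| \, (1 \ot b) = 1 \ot b \quad\text{whenever}\;\; b \in B' \;\;\text{and}\;\; |z^*| \, b = b \; .$$
\end{lemma}
\begin{proof}
By (F1), $y$ and $z$ define a unital $*$-homomorphism $\alpha : \cC \ot \cC \to B \ot B'$. The algebra $\cC \ot \cC$ consists of the continuous functions $f : [0,1]^2 \to M_2 \ot M_2$ with $f(0,t) \in 1 \ot M_2$ and $f(s,0) \in M_2 \ot 1$ for all $s,t$. Choose a continuous path of unitaries $(U_\lambda)_{\lambda \in [0,1]}$ in $M_2 \ot M_2$ from $U_0 = 1$ to the flip $U_1$. Writing $\gamma = t + s(1-t)$, define $f(0,0) = 0$ and
$$f(s,t) = \gamma \; U_{t/\gamma} \, (e_{12} \ot 1) \, U_{t/\gamma}^* \quad\text{for}\;\; (s,t) \neq (0,0) \; .$$
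Then $f$ is a contraction in $\cC \ot \cC$ with $f^2 = 0$ and $\df(f) = 1-\gamma = (1-s)(1-t)$. So $x = \alpha(f)$ has the required defect.

The function $|f^*| - 1 \ot t e_{11}$ vanishes when $t = 1$. It is therefore a norm limit of multiples of the central element $1-t$. Thus $|x^*| - 1 \ot |z^*|$ is a norm limit of left multiples of $1 \ot \df(z)$. If $|z^*| b = b$, then $|z| b = 0$ and $\df(z) b = 0$. Hence $|x^*| (1 \ot b) = 1 \ot |z^*| b = 1 \ot b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.char}]
By Lemma \ref{lem.full}, after replacing $D$ by a tensor power, we may assume that $D$ contains a full contraction with square zero. Let $\alpha : \cC \to D$ be the associated $*$-homomorphism. Then $\alpha(t e_{11})$ is full. So for $\eps > 0$ small enough, $b := \alpha((t-\eps)_+ e_{11})$ is full as well. Put
$$z = \alpha\bigl(\min(t/\eps,1) \, e_{12}\bigr) \quad\text{and}\quad d = \df(z) \; .$$
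Then $z$ is a contraction with square zero, $|z^*| b = b$ and $db = 0$. Also, $b$ is orthogonal and equivalent to $\alpha((t-\eps)_+ e_{22})$. Since $b$ is full, we can fix $N \geq 2$ such that
\begin{equation}\label{eq.basic}
[1] \leq N[b] \; , \qquad [d] + [b] \leq [1] \; , \qquad 2[b] \leq [1] \; .
\end{equation}
Because $[d] \leq [1] \leq N[b]$, we get
$$(N+1)[d] \leq N[d] + N[b] \leq N[1] \; .$$
Adding copies of $[d] \leq [1]$ gives $(m+1)[d] \leq m[1]$ for all $m \geq N$. Therefore,
$$(N+n+1) \, [d^{\ot n} \ot d] \leq (N+n) \, [d^{\ot n} \ot 1] \; ,$$
and by induction,
\begin{equation}\label{eq.small}
(N+n) \, [d^{\ot n}] \leq N[1] \quad\text{in}\;\; D^{(n)} \;\;\text{for all}\;\; n \geq 1 \; .
\end{equation}

Choose $r$ with $2^r \geq N$. By \eqref{eq.basic}, we have $N[b^{\ot r}] \leq [1]$ in $D^{(r)}$ and $[1] \leq N^{r+1} [b^{\ot r} \ot b]$ in $D^{(r+1)}$. Put $n = N^{r+1}$. Using \eqref{eq.small} for the second inequality, we find in $D^{(n)} \ot D^{(r)} \ot D$ that
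\begin{equation}\label{eq.compare}
[d^{\ot n} \ot 1 \ot 1] \leq n \, [d^{\ot n} \ot b^{\ot r} \ot b] \leq N \, [1 \ot b^{\ot r} \ot b] \leq [1 \ot 1 \ot b] \; .
\end{equation}

Repeated use of Lemma \ref{lem.join} yields a contraction $y \in D^{(n)}$ with square zero and defect $d^{\ot n}$. Apply the lemma once more, to $y \ot 1 \in D^{(n)} \ot D^{(r)}$ and $z \in D$. We obtain a contraction $x$ with square zero such that
$$\df(x) = d^{\ot n} \ot 1 \ot d \quad\text{and}\quad |x^*| \, (1 \ot 1 \ot b) = 1 \ot 1 \ot b \; .$$
By \eqref{eq.compare}, $\df(x) \precsim 1 \ot 1 \ot b \precsim (|x^*| - \frac{1}{2})_+$. Now (F2) provides a unital $*$-homomorphism $\cZ_{2,3} \to D^{(n+r+1)}$.

Finally, let $A$ be unital and separable, and assume that $F(A)$ has no characters. Then an identity of the form \eqref{eq.comm} holds in $F(A)$. The elements appearing in it generate a separable unital subalgebra $D$ without characters. By (F3) and the first part of the proof, $\cZ_{2,3}$ maps unitally into $F(A)$. By (F4), $A$ is $\cZ$-stable. The converse was noted in the introduction.
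\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.family}]
Write $G = G_H$ and $A = \Cr(G)$. Simplicity, uniqueness of the trace and strict comparison follow from Lemma \ref{lem.selfless}. For $h \in H$, denote by $h_n \in W$ the copy of $h$ in position $n$. Every $g \in G$ commutes with the entire $n$'th copy of $H$ when $n$ is large. So the sequences $(u_{h_n})_n$ are central, both in $\rL G$ and in $A$. Taking $h \neq e$, we see that $\rL G$ has property Gamma.

If $H$ is non-abelian, two of these sequences do not asymptotically commute, and $\rL G$ is McDuff. If $H$ is abelian, then so is $W$. Let $(x_n)$ be a central sequence in $\rL G$ and fix $J \subset I$ with $|J|=2$. Lemma \ref{lem.gap}, applied to the vectors $x_n \delta_e$, shows that $\|x_n - E_{\rL W_J}(x_n)\|_2 \to 0$, where $E_{\rL W_J}$ is the trace preserving conditional expectation. So any two central sequences asymptotically commute, and $\rL G$ is not McDuff.

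If $H$ is amenable, then so is $W$, and $A$ is not $\cZ$-stable by Lemma \ref{lem.character}. Assume that $H$ is non-amenable. Then $\Cr(H)$ has no characters. The embeddings $\Cr(H) \to A : u_h \mapsto u_{h_n}$ combine into a unital $*$-homomorphism $\Cr(H) \to F(A)$. So $F(A)$ has no characters either, and $A$ is $\cZ$-stable by Theorem \ref{thm.char}.
\end{proof}

\end{document}
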